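\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Rs}{\mathscr R}
\newcommand{\NN}{\mathsf N}
\newcommand{\yy}{\mathsf y}
\newcommand{\BB}{\mathsf B}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Counting Ruelle--Pollicott resonances on manifolds with hyperbolic cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

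\begin{document}
\maketitle

\begin{abstract}
We prove a Weyl upper bound, with optimal exponent and optimal constant, for the
Ruelle--Pollicott resonances of negatively curved manifolds with hyperbolic cusps.
It holds in every vertical strip, without a pinching condition. We also obtain an
explicit essential spectral gap and a resonance expansion of correlations.
\end{abstract}

Let $\varphi_t$ be a flow with generator $X$ which preserves a measure $\mu$. The
Laplace transforms of its correlation functions are the matrix coefficients of
\[
\Rs(s)=(s-X)^{-1}=\int_0^\infty e^{-st}e^{tX}\,dt,\qquad e^{tX}f=f\circ\varphi_t,
\qquad \Re s>0 .
\]
For hyperbolic flows with compact trapped set they extend meromorphically, and
their poles are the Ruelle--Pollicott resonances \cite{Pol,Rue,BL,FS,DG}.

In this paper $\varphi_t$ is the geodesic flow on $M=S^*N$, where $N$ has dimension
$d+1$, strictly negative curvature and finitely many hyperbolic cusps
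(Definition~\ref{def:adm}). The measure $\mu$ is the Liouville measure, of mass
$\operatorname{vol}(N)\operatorname{vol}(\mathbb S^d)$. Here the trapped set is not
compact. Guedes Bonthonneau and Weich \cite[Theorem 1]{GBW} proved that
$\Rs(s):C_c^\infty(M)\to\mathcal D'(M)$ nevertheless extends meromorphically to $\C$,
with residues of finite rank. (Their resolvent is $-\Rs(s)$.) We write $\Res$ for the
list of poles, each repeated according to the rank of its residue. Their theorem
gives no bound on the number of resonances or on $\Rs(s)$ as $|\Im s|\to\infty$. Our
purpose is to supply such bounds.

Let $0<\chi_1\le\dots\le\chi_d$ be the positive Lyapunov exponents of $\mu$, and put
\[
\lambda_\beta=\sum_{j=1}^d\big(\beta_j+\tfrac12\big)\chi_j,\qquad \beta\in\N^d,
\quad \N=\{0,1,\dots\}.
\]

\begin{theorem}\label{thm:count}
For all $A,\varepsilon>0$ there is $L_0$ such that, for every $L\ge L_0$,
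\[
\limsup_{T\to+\infty}\ \frac1{2LT^d}\sum_{\substack{s\in\Res\\|\Im s-T|\le L}}(\Re s+A)_+
\ \le\ \frac{\mu(M)}{(2\pi)^{d+1}}\sum_{\beta\in\N^d}(A-\lambda_\beta)_+ +\varepsilon .
\]
\end{theorem}

The right hand side is what one would find if each line $\Re s=-\lambda_\beta$ carried
resonances with the Weyl density of $\sqrt{\Delta_N}$.

\begin{corollary*}
Let $A,\varepsilon>0$. As $T\to+\infty$:
\begin{enumerate}[(i)]
\item there are $\mathcal O(T^d)$ resonances with $\Re s\ge-A$ and $|\Im s-T|\le1$;
\item $\displaystyle\sum_{s\in\Res,\ 0\le\Im s\le T}(\Re s+A)_+\le
\frac{\mu(M)\,T^{d+1}}{(d+1)(2\pi)^{d+1}}\sum_\beta(A-\lambda_\beta)_+ +o(T^{d+1})$;
\item there are $o(T^{d+1})$ resonances with
$\Re s\ge-\frac12(\chi_1+\dots+\chi_d)+\varepsilon$ and $|\Im s|\le T$.
\end{enumerate}
\end{corollary*}
\begin{proof}
For (i), use Theorem~\ref{thm:count} with $A+1$. For (ii), sum over consecutive
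windows and let $\varepsilon\to0$. For (iii), take $A=\lambda_0$ in (ii) and use that
$\Res$ is invariant under complex conjugation.
\end{proof}

Our second result gives a half-plane with only finitely many resonances. Let $E_s$ be
the stable bundle and
\[
\gamma=\lim_{t\to+\infty}\frac1{2t}\log\sup_{x\in M}\big|\det d\varphi_t|_{E_s(x)}\big|<0 .
\]

\begin{theorem}\label{thm:gap}
Let $\gamma<\gamma'<0$. There are finitely many resonances in $\{\Re s\ge\gamma'\}$.
For $f,f'\in C_c^\infty(M)$, the function $\langle\Rs(s)f,f'\rangle$ is polynomially
bounded on $\{\gamma'\le\Re s\le1,\ |\Im s|\gg1\}$, and as $t\to+\infty$
\[
\int_M(f\circ\varphi_t)f'\,d\mu=\sum_{\Re s_0\ge\gamma'}
\operatorname*{res}_{s=s_0}e^{ts}\langle\Rs(s)f,f'\rangle+\mathcal O(e^{\gamma't}).
\]
\end{theorem}

Neither the exponent nor the constant in Theorem~\ref{thm:count} can be lowered. For
closed hyperbolic manifolds, (ii) is an asymptotic equality for every $A$
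\cite{DFG,FT}. In Section~\ref{sec:sharp} we check that it is also an equality for
congruence surfaces when $A\le3/2$, and that $\gamma$ is optimal for them. We do not
prove a matching lower bound in variable curvature.

Let us compare these statements with earlier work. For closed manifolds, the first
counting bound is due to Faure and Sj\"ostrand \cite{FS}, and (i) was proved by
Datchev, Dyatlov and Zworski \cite{DDZ}. Still in the closed case,
Theorem~\ref{thm:gap} is due to Tsujii \cite{Tsu}, after Liverani's proof of
exponential mixing \cite{Liv}; see also \cite{NZ,CG}. Faure and Tsujii \cite{FT} showed
that the resonances of a closed contact Anosov flow lie in bands. They proved a Weyl
law for the bands that are isolated, which is a pinching condition, and concentration
of an isolated first band on a line. Related concentration results for damped waves
were obtained by Sj\"ostrand \cite{Sjo} and, with Lyapunov exponents, by Klein
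\cite{Kle}. With cusps, exponential mixing is known in constant curvature, even in
infinite volume \cite{LP}, and counting results exist for the resonances of the
Laplacian \cite{Bon}. We know of no published version of either theorem for cusp
manifolds of variable curvature.

The proof studies one operator $K$, the flow at a large time $t$ localized at
frequency $T$. We measure functions at the scale $T^{-1/2}$, with cone norms like those
of Baladi and Tsujii \cite{BT}. Locally, $K$ then reduces to a linear model which is
handled by a Taylor expansion. This scale and this model come from the work of Faure
and Tsujii \cite{Fau,Tsu,FT}. The obstacle is the zeroth Fourier mode in the cusps,
which produces essential spectrum on weighted spaces. The indicial resolvent used in
\cite{GBW} to deal with it comes with no estimate uniform in $T$. We add instead to the
norm a term that records the regularity of this mode along descending geodesics, and we
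insert in $K$ a polynomial in $X$ that cancels finitely many moments along ascending
ones. The resonances then give eigenvalues of $K$ on a single Banach space. We count
them by a volume argument in the manner of Carl and Triebel \cite{CT}.

Section~\ref{sec:geom} describes the geometry. Section~\ref{sec:local} contains the
norms and the local estimates, and the linear model is treated in
Appendix~\ref{app}. Section~\ref{sec:zero} deals with the zeroth mode. The theorems are
proved in Section~\ref{sec:proof}, and Section~\ref{sec:sharp} gives the example.

\section{Geometric preliminaries}\label{sec:geom}

\subsection{The geodesic flow in the cusps}

\begin{definition}\label{def:adm}
As in \cite{GBW}, $N$ is a complete connected Riemannian manifold of strictly negative
curvature. It is the union of a compact core and of finitely many cusps
$[y_0,\infty[\,\times\R^d/\Lambda$, on which the metric is $(dy^2+d\theta^2)/y^2$. We
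allow the number of cusps to be zero.
\end{definition}

After dilating $(y,\theta)$ and the lattices, we may take $y_0=1/10$. Let
$M_0\subset M$ be the complement of the sets $\{y\ge1/4\}$. It is open and relatively
compact, and it meets every orbit. Set $\yy=\max(y,1)$ in the cusps and $\yy=1$
elsewhere. Then $\log\yy$ is $1$-Lipschitz and integrable.

Let $\widetilde M$ be the cosphere bundle of the universal cover of $N$. With the Sasaki
metric it has bounded geometry, and $X$ and the Liouville form $\alpha$ have bounded
derivatives. We write $\BB(x,r)$ for its balls, and identify functions on $M$ with
their lifts. The splitting $\ker\alpha=E_u\oplus E_s$ is uniformly continuous, its
angles are bounded below, and there are $\underline\chi,\overline\chi>0$ with
\[
C^{-1}e^{-\overline\chi t}\|\xi\|\le\|d\varphi_t\xi\|\le Ce^{-\underline\chi t}\|\xi\|,
\qquad \xi\in E_s,\ t\ge0 .
\]
The same holds for $E_u$ in negative time; see \cite[Section 1.1]{GBW}. The measure
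$\mu$ is ergodic \cite[Chapter 7]{PPS}. Hence, if $a_1(x)\ge\dots\ge a_d(x)$ are the
singular values of $d\varphi_t|_{E_s(x)}$, Oseledets' theorem gives
\begin{equation}\label{eq:osel}
t^{-1}\log a_j\longrightarrow-\chi_j\quad\text{almost everywhere and boundedly.}
\end{equation}

In a cusp, write a unit vector as $(\cos\vartheta,\omega\sin\vartheta)$ with
$\omega\in\mathbb S^{d-1}$, where $\vartheta=0$ points up the cusp. Then
$X=y\cos\vartheta\,\partial_y+y\sin\vartheta\,\omega\cdot\partial_\theta
+\sin\vartheta\,\partial_\vartheta$. Put
\[
v=\frac{\sin\vartheta}{2y}\,\omega,\qquad b=\log\frac{\sin^2(\vartheta/2)}y,\qquad
b'=\log\frac y{\cos^2(\vartheta/2)} .
\]
A direct computation gives
\begin{equation}\label{eq:coord}
Xv=0,\qquad Xb=Xb'=1,\qquad b=b'+2\log|v|,\qquad 1/y=e^b+e^{-b'} .
\end{equation}
The functions $(\theta,v,b)$ are smooth coordinates on $\{\vartheta\ne0\}$, and
$(\theta,v,b')$ are smooth coordinates on $\{\vartheta\ne\pi\}$. In them
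$d\mu=2^dd\theta\,dv\,db=2^dd\theta\,dv\,db'$. We denote by $u^0$ the average in
$\theta$ of a function $u$.

\subsection{Contact charts}

Write the points of $\R^{2d+1}$ as $(z,\tau)$ with $z=(p,q)$, and let
$\alpha_0=d\tau+q\cdot dp$. A \emph{frame} at $x$ is a linear isomorphism
$e:\R^{2d}\to\ker\alpha(x)$ with $e^*d\alpha=dq\wedge dp$, which sends the $p$-space
onto $E_u$ and the $q$-space isometrically onto $E_s$. Frames and their inverses are
uniformly bounded, and two frames at $x$ differ by $(p,q)\mapsto(Op,Oq)$ with $O$
orthogonal. In suitable frames at $x$ and $\varphi_tx$,
\begin{equation}\label{eq:D}
d\varphi_t:(p,q)\mapsto(D^{-1}p,Dq),\qquad D=\operatorname{diag}(a_1(x),\dots,a_d(x)).
\end{equation}

A \emph{chart} is an embedding $\Theta$ of an open subset of $\R^{2d+1}$ into
$\widetilde M$ with $\Theta^*\alpha=\alpha_0$. It sends $\partial_\tau$ to $X$ and
Lebesgue measure to $\mu$. It is \emph{adapted} if, at each point, the map
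$Z\mapsto d\Theta(Z,-q\cdot Z_p)$ equals $e\iota$ with $e$ a frame and
$\|\iota-1\|\le1/100$. Moser's proof of the Darboux theorem is uniform on
$\widetilde M$. So each frame $e$ at each point $x$ is the derivative at $0$ of an adapted
chart with $\Theta(0)=x$, defined on a ball of fixed radius and satisfying uniform
$C^\infty$ bounds. We call these charts \emph{standard}.

\section{Anisotropic norms and local estimates}\label{sec:local}

\subsection{The operator $K$}

Fix $A>0$ and $0<\varepsilon<1$. Put $B=A+1$ and $\rho=B+1$, and choose integers $n,k,m$
with
\begin{equation}\label{eq:param}
n\ge2B,\quad (k+1)\underline\chi>A+\rho,\quad m>\max(2k+2,n)+d,\quad
(m-k-1)\underline\chi>d\overline\chi .
\end{equation}
Let $P(s)=\prod_{j=d}^{d+2n}(s+j/2)$. Its zeros are among the points where the indicial
roots of \cite{GBW} cross. For a function $g$ on $\R$ we write
\[
\tilde g(s)=\int g(\tau)e^{s\tau}d\tau,\qquad
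S_gu=\int Lg(L\tau)e^{-iT\tau}\,u\circ\varphi_\tau\,d\tau .
\]
Fix an even $\psi\ge0$ in $C_c^\infty(]-\frac12,\frac12[)$ with integral $1$, and set
$S=S_\psi$. Fix a Schwartz function $g_0$ such that $r\mapsto\tilde g_0(ir)$ takes values
in $[0,1]$, equals $1$ on $[-1,1]$, and vanishes for $|r|\ge1+\varepsilon$. Given
$0<\eta<1/10$, pick $g\in C_c^\infty(\R)$ with $\|g-g_0\|_{L^1}<\eta$. We define
\[
G=\frac{P(X)}{P(iT)}S_g,\qquad K=e^{At}\,S\,G\,e^{tX}S .
\]
Integration by parts gives $G=S_{g_T}$, where $g_T\to g$ in $C_c^\infty$ as $T\to\infty$.

The parameters are always chosen in the following order, each one depending on those
before it:
\[
t\gg1;\qquad \eta\ll1,\ g,\ R\gg1;\qquad\text{the cubes of
Proposition~\ref{prop:cell}};\qquad L\gg1;\qquad T=1/h\gg1 .
\]
Here $R$ is a frequency cutoff. \emph{The letter $C$ denotes constants which depend on
none of these parameters.} Constants $C_*$ may depend on $t,g,R$, but not on the cubes,
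$L$ or $T$. Exponents $C_0,C_1,C_2$ are independent of $T$.

We have $K=\int\mathsf k(\tau)e^{\tau X}d\tau$, where $\mathsf k$ is supported in
$[t-1,t+1]$ and $\|\mathsf k\|_{L^1}\le Ce^{At}$. The symbol of $K$ is
\[
F(s)=\tilde{\mathsf k}(s)=e^{t(s+A)}\,\tilde\psi\Big(\frac{s-iT}L\Big)^2\,
\tilde g\Big(\frac{s-iT}L\Big)\frac{P(s)}{P(iT)} .
\]
Since $\tilde\psi(ir)\ge\cos\frac12$ and $|\tilde g(ir)|\ge\frac9{10}$ for $|r|\le1$, we get
\begin{equation}\label{eq:F}
|F(s)|\ge\tfrac12e^{t(\Re s+A)}\qquad\text{for }-A\le\Re s\le1,\ |\Im s-T|\le L .
\end{equation}

\subsection{The norms}

For $c>0$, $j\in\{0,1\}$ and $\xi=(\xi_p,\xi_q)\in\R^{2d}$, let
\[
W_c(\xi)=\langle\xi\rangle^{-m}\big\langle(|\xi_q|-c|\xi_p|)_+\big\rangle^{2m},\qquad
\|u\|_{c,j}=\|\langle\xi\rangle^jW_c\,\hat u\|_{L^2(\R^{2d})} .
\]
This weight has order $-m$ in the cone $|\xi_q|\le c|\xi_p|$ and order $m$ away from it.
It is moderate: $W_c(\xi+\xi')\le CW_c(\xi)\langle\xi'\rangle^{3m}$. In particular
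multiplication by smooth functions is bounded for these norms.

Let $(c,c')=(\frac12,1)$ or $(1,2)$. Suppose that $\kappa$ ranges over a
$C^\infty$-bounded set of diffeomorphisms with $\|d\kappa-1\|\le1/20$ on a fixed ball, and
$a$ over a bounded set of smooth functions supported in that ball. Then
\begin{equation}\label{eq:inv}
\|a\cdot(u\circ\kappa)\|_{c',j}\le C\|u\|_{c,j}.
\end{equation}
Indeed, $\|u\|_{c,j}$ controls $u$ in $H^{j-m}$, and microlocally in $H^{j+m}$ outside the
cone of aperture $6c/5$. The norm $\|\cdot\|_{c',j}$ is controlled by the $H^{j-m}$ norm
and the $H^{j+m}$ norm outside the cone of aperture $c'$. The transpose of $d\kappa$ maps
the first cone well inside the second. So \eqref{eq:inv} is the coordinate invariance of
microlocal Sobolev regularity.

Fix a radial $w\in C_c^\infty(\{|Z|<2\})$ equal to $1$ on $\{|Z|\le1\}$. For a frame $e$
at $x\in\widetilde M$, put
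\[
u_x(Z)=u\big(\exp_x(h^{1/2}eZ)\big),\qquad \NN^j_x(u)=\|wu_x\|_{1,j},\qquad \NN_x=\NN^0_x .
\]
These seminorms do not depend on the frame. With a measurable choice of frames on $M$,
we let $Vu(x,\xi)=W_1(\xi)\widehat{wu_x}(\xi)$. For $r\in\{0,\rho\}$ we define the Hilbert
norms
\[
\|u\|_r^2=\int_M\yy^{-2r}\,\NN_x(u)^2d\mu(x)=\|\yy^{-r}Vu\|^2_{L^2(M\times\R^{2d})} .
\]

There are similar seminorms in charts. For $f$ on $\R^{2d}$ and $z=(p,q)$, let
$f^z(Z)=e^{-iT^{1/2}q\cdot Z_p}f(z+h^{1/2}Z)$. With $w_+=w(\cdot/3)$ and $w_-=w(4\,\cdot)$,
put
\[
\NN^{+,j}_z(f)=\|w_+f^z\|_{1/2,j},\qquad \NN^-_z(f)=\|w_-f^z\|_{2,0} .
\]
For $f$ on $\R^{2d+1}$, the subscript $(z,\tau)$ means that these are applied to
$f(\cdot,\tau)$.

\begin{lemma}\label{lem:comp}
Let $\Theta$ be an adapted chart and $x=\Theta(z,\tau_0)$. For $L$ and then $T$ large,
\begin{align}
\NN^j_x(Su)&\le CL\int_{|\tau|\le1/L}\NN^{+,j}_{(z,\tau_0+\tau)}(u\circ\Theta)\,d\tau,
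\label{eq:c1}\\
\NN^-_{(z,\tau_0)}\big((Su)\circ\Theta\big)&\le CL\int_{|\tau|\le1/L}
\NN_{\varphi_\tau x}(u)\,d\tau .\label{eq:c2}
\end{align}
The constant $C$ does not depend on $\Theta$. The thresholds for $L$ and $T$ depend only
on the $C^\infty$ bounds of $\Theta$ and on the distance from $(z,\tau_0)$ to the boundary
of its domain.
\end{lemma}
\begin{proof}
Write $f=u\circ\Theta$, $\psi_L=L\psi(L\,\cdot)$ and $x_\tau=\varphi_\tau x$. In the chart,
the hypersurface $\exp_{x_\tau}(\ker\alpha)$ is locally a graph
$\{(z+h^{1/2}Z,\tau_0+\tau+\sigma_\tau(Z))\}$. Here $\sigma_\tau(0)=0$, and for bounded $Z$
the function $\sigma$ is $\mathcal O(h^{1/2})$ together with its derivatives in $(\tau,Z)$.
Using at $x_\tau$ the frame $e$ given by adaptedness, we have
\[
u_{x_\tau}(\kappa_\tau(Z))=f\big(z+h^{1/2}Z,\tau_0+\tau+\sigma_\tau(Z)\big),
\]
where $\kappa_\tau-\iota\to0$ in $C^\infty$ as $h\to0$.

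The form $\alpha_h=T\,(\exp_{x_\tau}(h^{1/2}e\,\cdot))^*\alpha$ is uniformly bounded in
$C^\infty$, because the hypersurface is tangent to $\ker\alpha$ at $x_\tau$. Let
$\Phi_\tau=T\sigma_\tau+T^{1/2}q\cdot Z_p$. From $\Theta^*\alpha=\alpha_0$ we get
$d\Phi_\tau=\kappa_\tau^*\alpha_h-Z_q\cdot dZ_p$. So for large $T$ both $\kappa_\tau$ and
$\Phi_\tau$ satisfy $C^\infty$ bounds independent of $\Theta$. Changing the time variable
in the integral that defines $S$ gives
\begin{align*}
(Su)_x(\kappa_0(Z))&=\int\psi_L(\tau-\sigma_0)\,e^{-iT\tau+i\Phi_0}\,
f(\cdot,\tau_0+\tau)^z(Z)\,d\tau,\\
\big((Su)\circ\Theta\big)(\cdot,\tau_0)^z(Z)&=\int\psi_L(\tau+\sigma_\tau)
(1+\partial_\tau\sigma_\tau)\,e^{-iT\tau-i\Phi_\tau}\,u_{x_\tau}(\kappa_\tau(Z))\,d\tau .
\end{align*}
The amplitudes vanish for $|\tau|>1/L$, and their $Z$-derivatives are bounded by $CL$.
Moreover $w_+=1$ on the support of $w\circ\kappa_0$, and $w\circ\kappa_\tau=1$ on the
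support of $w_-$. Now apply \eqref{eq:inv} under the integrals.
\end{proof}

\subsection{The estimate in a cell}

Let $H^{+,j}$ and $H^-$ be the Hilbert spaces of distributions on $\R^{2d}$ normed by the
$L^2(dz)$ norms of $\NN_z^{+,j}$ and $\NN^-_z$. Let
$\phi_\xi(x)=\pi^{-d/4}e^{-|x-\xi_1|^2/2+i\xi_2\cdot x}$ be the coherent states on $\R^d$.
Then $\mathcal Vf(\xi)=(2\pi)^{-d/2}\langle f,\phi_\xi\rangle$ is an isometry from
$L^2(\R^d)$ into $L^2(\R^{2d})$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:lin}
There are operators $E_\beta:L^2(\R^d)\to H^{+,1}$, $|\beta|\le k$, of norm at most $C$,
with the following properties.
\begin{enumerate}[(i)]
\item Let $D=\operatorname{diag}(a_j)$ with $0<a_j\le a_1\le1/10$ and
$\det D\ge a_1^{m-k-1}$. For $f\in H^-$,
\[
f(D^{-1}p,Dq)=(\det D)^{1/2}\Big(\sum_{|\beta|\le k}a^\beta E_\beta f_\beta+f_*\Big),
\qquad a^\beta=\prod_j a_j^{\beta_j}.
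\]
Here $f_\beta$ and $f_*$ are linear in $f$, with $\|f_\beta\|_{L^2}\le C\|f\|_{H^-}$ and
$\|f_*\|_{H^{+,0}}\le Ca_1^{k+1}\|f\|_{H^-}$.
\item Let $Q\subset\operatorname{int}Q'$ be closed cubes in $\R^{2d}$, and
$Q'_h=\{h^{-1/2}(q,-p):(p,q)\in Q'\}$. As $h\to0$,
\[
\int_Q\NN^{+,0}_z(E_\beta f)^2dz\le C\|\mathcal Vf\|_{L^2(Q'_h)}^2+o(1)\|f\|^2_{L^2} .
\]
\end{enumerate}
\end{lemma}

By \eqref{eq:param}, the matrix \eqref{eq:D} satisfies the assumptions of (i) for large
$t$. We write
\[
\mathscr N=2LT^d/(2\pi)^{d+1}.
\]

\begin{proposition}\label{prop:cell}
For large $t$ there is $\delta>0$ with the following property. Let $\Theta$ be a standard
chart at $x_0$, for a frame in which \eqref{eq:D} holds. Let
$\Omega\subset\operatorname{int}\Omega'$ be closed cubes of $\R^{2d+1}$ centred at $0$, with
sides at most $\delta$. Put $\nn(u)^2=\int_{\varphi_t\Theta(\Omega')}\NN_x(u)^2d\mu$. For $L$
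and then $T$ large, uniformly in $x_0$, we have on $\Theta(\Omega)\times\R^{2d}$
\[
VKu=e^{At}(\det D)^{1/2}\Big(\sum_{|\beta|\le k}a^\beta V_\beta+V_*\Big),
\]
where, in $L^2(\Theta(\Omega)\times\R^{2d})$,
\begin{gather*}
\|V_*\|\le Ca_1^{k+1}\nn(u),\qquad \|\langle\xi\rangle V_\beta\|\le C\nn(u),\\
\|V_\beta\|\le C\|J_\beta u\|+C\eta\,\nn(u).
\end{gather*}
Here $J_\beta$ is a linear map into a Hilbert space of dimension at most
$(1+2\varepsilon)\mathscr N|\Omega'|$, and $\|J_\beta u\|\le C\nn(u)$.
\end{proposition}
\begin{proof}
Let $\ell(p,q,\tau)=(D^{-1}p,Dq,\tau)$. It preserves $\alpha_0$, so
$\Theta'=\varphi_t\circ\Theta\circ\ell^{-1}$ is a chart. Its derivative at $0$ is a frame,
and its $C^\infty$ bounds depend only on $t$. Hence it is adapted near $\ell(\Omega')$ if
$\delta$ is small.

Take cubes $\Omega\subset\Omega_1\subset\Omega_2\subset\Omega_3\subset\Omega'$, each in the
interior of the next. Let $w_1$ be a cutoff with values in $[0,1]$, equal to $1$ on
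$\ell(\Omega_2)$ and supported in the interior of $\ell(\Omega_3)$. Put
$f=w_1\cdot(Su)\circ\Theta'$. For large $T$ the functions $w_1(z+h^{1/2}\cdot,\tau)$ obey
absolute $C^\infty$ bounds. So \eqref{eq:c2} for $\Theta'$, squared and integrated, gives
$\|f\|_{L^2(\R;H^-)}\le C\nn(u)$.

In the chart, $G$ is a convolution in $\tau$ with support of size $\mathcal O(1/L)$.
Therefore $(Ge^{tX}Su)\circ\Theta=G(f\circ\ell)$ near $\Omega_1$. Its Fourier multiplier is
bounded by $2$, and by $\eta$ at frequencies farther than $(1+\varepsilon)L$ from $T$. Apply
Lemma~\ref{lem:lin}(i) for each $\tau$. Let $V_\beta$ and $V_*$ be the images under $VS$ of
$E_\beta Gf_\beta$ and $Gf_*$, transported by $\Theta$. The first two bounds follow from
\eqref{eq:c1}.

Let $\Pi$ be the projection on the $\tau$-frequencies within $(1+\varepsilon)L$ of $T$. Write
$\Omega'=Q'\times I'$ and $O=Q'_h\times I'$. By \eqref{eq:c1} and Lemma~\ref{lem:lin}(ii),
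\[
\|V_\beta\|\le C\|\mathcal V\Pi Gf_\beta\|_{L^2(O)}+C\eta\,\nn(u).
\]
We conclude by Landau's trace argument \cite{Lan}. Let
$\mathcal P=\mathcal V\mathcal V^*\otimes\Pi$ and $\mathcal T=\mathcal P1_O\mathcal P$. The
kernel of the projection $\mathcal P$ has modulus
\[
(2\pi)^{-d}e^{-|\xi-\xi'|^2/4}\,
\frac{|\sin((1+\varepsilon)L(\tau-\tau'))|}{\pi|\tau-\tau'|}.
\]
Thus $\tr\mathcal T=(1+\varepsilon)\mathscr N|\Omega'|$. Also $\tr(\mathcal T-\mathcal T^2)$ is
the integral of the square of this modulus over $O\times O^c$, which is $o(\mathscr N)$ as
$L,T\to\infty$. The number of eigenvalues of $\mathcal T$ larger than $\eta^2$ is at most
$\tr\mathcal T+\eta^{-2}\tr(\mathcal T-\mathcal T^2)$. We let $J_\beta u$ be the projection
of $\mathcal V\Pi Gf_\beta$ on the corresponding eigenspaces.
\end{proof}

\begin{corollary}\label{cor:glob}
We have
\begin{align}
\|Ku\|_0&\le Ce^{At}\sup_M(a_1\cdots a_d)^{1/2}\,\|u\|_0,\label{eq:norm}\\
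\|1_{|\xi|>R}\,\yy^{-\rho}VKu\|_{L^2}&\le Ce^{(A+\rho)t}
\big(e^{-(k+1)\underline\chi t}+R^{-1}\big)\|u\|_\rho .\label{eq:high}
\end{align}
\end{corollary}
\begin{proof}
Use cubes of sides $\delta/2$ and $\delta$, so that $\BB(x_0,\delta/C)\subset\Theta(\Omega)$
and $\Theta(\Omega')\subset\BB(x_0,C\delta)$. Square the estimates of
Proposition~\ref{prop:cell} and integrate over $x_0\in M$. For a function $\Phi\ge0$ on $M$,
unfolding gives
\begin{equation}\label{eq:unf}
\int_M\int_{\BB(x_0,r)}\Phi\,d\mu\,d\mu(x_0)=\int_M\Phi(x)\,\mu(\BB(x,r))\,d\mu(x).
\end{equation}
Since $\mu(\BB(x,r))\asymp r^{2d+1}$ for small $r$, the powers of $\delta$ cancel. Finally,
$\mu$ is invariant and $\yy\circ\varphi_t\le e^t\yy$.
\end{proof}

\subsection{Pairing with test functions}

In a chart, let $\NN^*_{(z,\tau)}(\Psi)$ be the $L^2$ norm of $1/W_2$ times the Fourier
transform of $w_-\overline\Psi(\cdot,\tau)^z$. Averaging $w_-^2$ over $z$ and using
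Parseval's identity, we find
\begin{equation}\label{eq:pair}
\Big|\int f\Psi\,dz\,d\tau\Big|\le C\int\NN^-_{(z,\tau)}(f)\,\NN^*_{(z,\tau)}(\Psi)\,dz\,d\tau .
\end{equation}
Note that $1/W_2\le\langle\xi\rangle^m$. Together with \eqref{eq:c2} and a partition of
unity, this gives, for $\Psi\in C_c^\infty(\BB(x,r))$,
\begin{equation}\label{eq:crude}
|\langle Su,\Psi\rangle|\le C_rT^{m/2}\|\Psi\|_{C^m}
\Big(\int_{\BB(x,r+1)}\NN_{x'}(u)^2d\mu(x')\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:HS}
For $x\in M$ and $|\xi|\le R$,
\[
\yy(x)^{-2\rho}|VKu(x,\xi)|^2\le C_*LT^d\big(1+h^{d/2}\yy(x)^d\big)\|u\|_\rho^2 .
\]
\end{lemma}
\begin{proof}
With $g_1=\psi*g_T$, the number $VKu(x,\xi)$ equals
\begin{equation}\label{eq:VK}
W_1(\xi)e^{At}\iint w(Z)e^{-iZ\cdot\xi}Lg_1(L\tau)e^{-iT\tau}
(Su)\big(\varphi_{t+\tau}\exp_x(h^{1/2}eZ)\big)\,dZ\,d\tau .
\end{equation}
In a standard chart $\Theta$ at $\varphi_tx$, the point $\varphi_t\exp_x(h^{1/2}eZ)$ has
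coordinates $(h^{1/2}\kappa(Z),\sigma(Z))$. The maps $\kappa^{\pm1}$ and $T\sigma$ have
derivatives bounded by constants $C_*$; for $T\sigma$ this uses tangency to $\ker\alpha$.
So \eqref{eq:VK} is the pairing of $(Su)\circ\Theta$ with
$\Psi=Lh^{-d}\Psi_0(h^{-1/2}z,\tau)$. Here $\Psi_0$ has bounded derivatives in its first
variable, and $\Psi$ is supported in $|z|\le C_*h^{1/2}$, $|\tau|\le C_*/L$. Hence
$\int\NN^*(\Psi)^2\le C_*Lh^{-d}$. By \eqref{eq:pair} and \eqref{eq:c2},
\[
|VKu(x,\xi)|^2\le C_*LT^d\int_{\mathcal Y}\NN_{x'}(u)^2d\mu(x'),
\]
where $\mathcal Y\subset\widetilde M$ is the $C_*h^{1/2}$-neighbourhood of
$\{\varphi_\tau x:|\tau-t|\le1/10\}$.

It remains to bound the multiplicity of the projection $\mathcal Y\to M$. It is bounded
over compact sets. High in a cusp, two points of $\mathcal Y$ with the same projection
differ by a translation in $\Lambda$, so they have the same $(\log y,\vartheta)$. Along an
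orbit, $(\log y,\vartheta)$ describes a plane curve of unit speed and curvature at most
$1$. The two points are therefore at distance at most $C_*h^{1/2}$, and the translation
has length at most $C_*h^{1/2}\yy(x)$. There are at most $C_*(1+h^{d/2}\yy(x)^d)$ such
translations.
\end{proof}

\section{The zeroth Fourier mode}\label{sec:zero}

For a small $v_0>0$, consider in each cusp the set
\[
\mathscr D=\{|v|<v_0,\ 2\log|v|<b<0\},
\]
which includes the points with $v=0$, $b<0$. By \eqref{eq:coord} it lies in $\{y>1/2\}$, and it
contains all points with $y$ large and $\vartheta\ne0$. It is star-shaped in $v$, and an orbit
that enters it stays there until $b=0$.

The tangent spaces of the torus $\{v=0,b=0\}$ are contracted in negative time, so they
coincide with $E_u$. By continuity and hyperbolicity, we can choose $v_0$ so that the
following holds. For $|v|\le v_0$ and $t'\ge-1$, the image under $\varphi_{t'}$ of the torus
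$\{(\theta,v,0)\}_\theta$ is, in any adapted chart, locally a graph
\begin{equation}\label{eq:graph}
q=Q(p,v),\quad\tau=\sigma(p,v),\qquad\text{with }\|\partial_pQ\|\le1/10 .
\end{equation}

\begin{definition}
For $u\in C_c^\infty(M)$, let
\[
[u]=\max_{|\beta|\le n}\ \sup_{\mathscr D}\ e^{Bb}\,|\partial_v^\beta u^0(v,b)|,
\]
where the supremum also runs over all the cusps. We set
$\mathscr U=\{u\in C_c^\infty(M):[u]<\infty\}$.
\end{definition}

\begin{lemma}\label{lem:aux}
There is $C_0\ge0$ such that $[Ku]\le Ce^{-t}[u]+T^{C_0}\|u\|_\rho$ for $u\in\mathscr U$.
\end{lemma}
\begin{proof}
Let $(v,b)\in\mathscr D$. If $b<-t-1$, then $(Ku)^0(v,b)=\int\mathsf k(\tau)u^0(v,b+\tau)d\tau$
only involves points of $\mathscr D$. This gives the bound $Ce^{At}e^{-B(t-1)}[u]\le Ce^{-t}[u]$.

Now let $b\ge-t-1$ and $t'=t+b\in[-1,t]$. The flow maps the torus at $(v,b)$ to the torus at
$(v,0)$ by a translation in $\theta$. So $(Ku)^0(v,b)$ is the average in $\theta$ of
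\[
e^{At}\int Lg_1(L\tau)e^{-iT\tau}(Su)\big(\varphi_{t'+\tau}(\theta,v,0)\big)\,d\tau .
\]
All these points lie in a compact set independent of $T$. Use a partition of unity and
standard charts, write the tori in the form \eqref{eq:graph}, shift $\tau$ by $\sigma$, and
differentiate in $v$. We obtain a finite sum of terms
\[
\iint(\partial_q^{\beta'}f)(p,Q(p,v),\tau)\,\Psi_0(p,\tau)\,dp\,d\tau,\qquad
f=(Su)\circ\Theta,\quad|\beta'|\le n,
\]
where each derivative of $\Psi_0$ is polynomially bounded in $T$.

Such a term is the pairing of $f$ with a distribution $\Psi$ carried by the graph. Consider
the Fourier transform of $w_-\overline\Psi(\cdot,\tau)^z$. Up to powers of $T$, it is
$\mathcal O(\langle\xi\rangle^n)$ everywhere. It decays rapidly in the cone
$|\xi_q|\le3|\xi_p|$, by non-stationary phase and \eqref{eq:graph}. Outside this cone
$W_2\ge\langle\xi\rangle^m/C$, and $m>n+d$. Hence $\NN^*(\Psi)$ is polynomially bounded in
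$T$, and we conclude by \eqref{eq:pair} and \eqref{eq:c2}.
\end{proof}

Along ascending geodesics, the bound $[u]$ allows a non-integrable singularity. The next
lemma shows that $P(X)$ removes its effect.

\begin{lemma}\label{lem:mom}
Let $u\in\mathscr U$ and $\Psi\in C_c^\infty(\BB(x,1))$, where $\lambda=\yy(x)$ is large
enough. With $n'=n+\deg P$,
\[
|\langle P(X)u^0,\Psi\rangle|\le C\lambda^B\,\|\Psi\|_{C^{n'}}\,[u] .
\]
\end{lemma}
\begin{proof}
Normalize $\|\Psi\|_{C^{n'}}=1$. Apply the isometry $(y,\theta)\mapsto(y,\theta)/\lambda$,
which brings $\Psi$ to height about $1$. Then $u^0$ becomes
$U(v,b)=u^0(v/\lambda,b-\log\lambda)$, and for $|\beta|\le n$
\begin{equation}\label{eq:U}
|\partial_v^\beta U|\le\lambda^Be^{-Bb}[u]\quad\text{on }
\{|v|<\lambda v_0,\ 2\log|v|-\log\lambda<b<\log\lambda\}.
\end{equation}
Integrate $\Psi$ in $\theta$. By a partition of unity, we may assume that the result is
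supported in a fixed compact set of one of the charts $(v,b)$ and $(v,b')$. In the first
case \eqref{eq:U} suffices. In the second we must estimate
\[
\iint U(v,b'+2\log|v|)\,\big(P(-\partial_{b'})\Psi\big)(v,b')\,\zeta(\log|v|)\,dv\,db',
\]
where $\zeta=1$ on a half-line $]-\infty,C]$ large enough to contain the values of $\log|v|$ on
the support of $\Psi$, and $\zeta=0$ on $[C+1,\infty[$.

Expand $U(\cdot,b)$ at fixed $b$, and $\Psi(\cdot,b')$ at fixed $b'$, to order $n-1$ at $v=0$.
Call the coefficients $U_\beta(b)$ and $\Psi_{\beta'}(b')$. By \eqref{eq:U}, a product that
contains a remainder is $\mathcal O(\lambda^B|v|^{n-2B}[u])$, and $n\ge2B$. In the variable
$r=\log|v|$, the other terms are constant multiples of
\begin{multline*}
\iint U_\beta(b'+2r)\,e^{jr}\zeta(r)\,P(-\partial_{b'})\Psi_{\beta'}(b')\,dr\,db'\\
=\iint U_\beta(b'+2r)\,P(-\tfrac12\partial_r)\big(e^{jr}\zeta(r)\big)\,\Psi_{\beta'}(b')\,dr\,db',
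\end{multline*}
with $j=d+|\beta|+|\beta'|$. We integrated by parts in $b'$ and then in $r$. There are no
boundary terms: $u$ has compact support and $y=e^{-b}$ when $v=0$, so $U_\beta(b)=0$ for
$b\ll0$. Since $P(-j/2)=0$, the last integrand is supported in $C\le r\le C+1$. There
\eqref{eq:U} gives the bound.
\end{proof}

\begin{lemma}\label{lem:top}
There is $C_1\ge0$ such that, for $u\in\mathscr U$, $\yy(x)\ge T$ and $|\xi|\le R$,
\[
|VKu(x,\xi)|\le T^{C_1}\Big(\yy(x)^B[u]+\yy(x)^{-1}
\Big(\int_{\BB(x,t+3)}\NN_{x'}(u)^2d\mu(x')\Big)^{1/2}\Big).
\]
\end{lemma}
\begin{proof}
Keep the factor $P(X)$ of $G$ on the side of $u$ in \eqref{eq:VK}. This gives
$VKu(x,\xi)=\langle P(X)Su,\Psi\rangle$, where $\Psi\in C_c^\infty(\BB(x,t+1))$ has each
$C^j$ norm polynomially bounded in $T$, uniformly in $x$ and $\xi$. Write $u=u^0+(u-u^0)$ in
the horoball that contains this ball. For $u^0$, move $S$ onto $\Psi$ and apply
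Lemma~\ref{lem:mom} with a partition of unity.

The other term is $\langle Su,\Psi'-\Psi''\rangle$. Here $\Psi'=P(-X)\Psi$, and $\Psi''$ is the
average of the translates of $\Psi'$ by $\theta$ in a fundamental domain of $\Lambda$. The
vector fields $y\partial_\theta$ have bounded derivatives, so
$\|\Psi'-\Psi''\|_{C^m}\le C_*\yy(x)^{-1}\|\Psi'\|_{C^{m+1}}$. Now use \eqref{eq:crude}.
\end{proof}

\section{Eigenvalues of $K$ and proof of the theorems}\label{sec:proof}

\subsection{Counting eigenvalues}

\begin{lemma}\label{lem:vol}
Let $K$ be a bounded operator on a complex Banach space $\mathscr B$. Suppose that
\[
\|Ku\|\le\tfrac14\|u\|+|\sigma Ju|,
\]
where $J:\mathscr B\to\C^r$ has norm at most $1$ for the Euclidean norm, and
$\sigma=\operatorname{diag}(\sigma_1,\dots,\sigma_r)\ge0$. Then the essential spectral radius
of $K$ is at most $1/4$. Its eigenvalues, counted with algebraic multiplicity, satisfy
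\[
\sum_{|\lambda|\ge1}\log|\lambda|\le\sum_{j=1}^r\big(\log^+\sigma_j+\log9\big).
\]
\end{lemma}
\begin{proof}
The operator $K^j$ has norm at most $4^{-j}$ on $\bigcap_{i<j}\ker JK^i$, which has finite
codimension. The first claim follows from Nussbaum's formula \cite{Nus}.

Take a maximal $\frac14$-separated subset of the ellipsoid $\{\sigma z:|z|\le1\}$. The balls
of radius $\frac18$ around its points are disjoint, and they lie in the ellipsoid with
semi-axes $\frac98\max(\sigma_j,1)$. So the first ellipsoid is covered by at most
$\nu=\prod_j(9\max(\sigma_j,1))^2$ balls of radius $\frac14$.

Let $E$ be the sum of the generalized eigenspaces with $|\lambda|\ge1$, and $E_1$ its unit
ball. If $u,u'\in E_1$ are sent by $\sigma J$ into the same ball, then $\|Ku-Ku'\|\le1$. Thus
$KE_1$ is covered by $\nu$ translates of $E_1$. Comparing volumes gives $|\det K|_E|^2\le\nu$.
\end{proof}

From now on $\mathscr B$ is the completion of $\mathscr U$ for the norm
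\[
\|u\|_{\mathscr B}=\|u\|_\rho+T^{-C_0-1}[u].
\]

\begin{proposition}\label{prop:eig}
For every large $t$, one can choose $\eta,g,R$ and $L_0$ so that the following holds for
$L\ge L_0$ and $T$ large. The operator $K$ is bounded on $\mathscr B$, its essential spectral
radius is at most $1/4$, and its eigenvalues satisfy
\[
\sum_{|\lambda|\ge1}\log|\lambda|\le t\mathscr N\Big((1+2\varepsilon)\mu(M)
\sum_\beta(A-\lambda_\beta)_+ +\varepsilon\Big).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:param}, we can take $t$, $R$ and $1/\eta$ so large that
\begin{equation}\label{eq:small}
Ce^{-t}+Ce^{(A+\rho)t}\big(e^{-(k+1)\underline\chi t}+R^{-1}+\eta\big)\le\tfrac1{20}
\end{equation}
for the finitely many constants $C$ that occur below. Let
\[
\sigma_\beta(x)=e^{At}\Big(\frac{\yy(\varphi_tx)}{\yy(x)}\Big)^\rho
\prod_ja_j(x)^{\beta_j+1/2}.
\]
Let $\eta'>0$ be small, depending on $t,g,R$. By Vitali's covering theorem, there are finitely
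many cells $\Theta_i(\Omega_i)\subset\Theta_i(\Omega_i')$ as in Proposition~\ref{prop:cell}, with
centres $x_i$, such that:
\begin{itemize}
\item the sets $\Theta_i(\Omega_i')$ embed disjointly in $M$;
\item the complement $M'$ of $\bigcup_i\Theta_i(\Omega_i)$ has measure less than $\eta'$;
\item $\log\yy$, $\log\yy\circ\varphi_t$ and the $\log\sigma_\beta$, $|\beta|\le k$, vary by at
most $1$ on each $\Theta_i(\Omega_i')$.
\end{itemize}
For $u\in\mathscr U$ we bound $\|Ku\|_{\mathscr B}$ by five terms. One is the seminorm. The
other four are the $L^2$ norms of $\yy^{-\rho}VKu$ on regions that cover $M\times\R^{2d}$. Put
$C_2=C_0+C_1+2$.

\emph{The seminorm.} By Lemma~\ref{lem:aux}, $T^{-C_0-1}[Ku]\le\frac1{20}\|u\|_{\mathscr B}$.

\emph{High frequencies.} By \eqref{eq:high}, the region $|\xi|>R$ contributes at most
$\frac1{20}\|u\|_\rho$.

\emph{The top of the cusps.} Consider $\yy\ge T^{C_2}$, $|\xi|\le R$. Since $\rho=B+1$,
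Lemma~\ref{lem:top} and \eqref{eq:unf} bound the contribution of this region by
$C_*T^{C_1-C_2}([u]+\|u\|_\rho)\le\frac1{20}\|u\|_{\mathscr B}$.

\emph{The cells.} Let $\nn_i$ and $J_{i,\beta}$ be the objects of Proposition~\ref{prop:cell}
for the $i$-th cell, multiplied by $\yy(\varphi_tx_i)^{-\rho}$. The sets
$\varphi_t\Theta_i(\Omega_i')$ are disjoint in $M$, so $\sum_i\nn_i(u)^2\le C\|u\|^2_\rho$. In
particular $u\mapsto(J_{i,\beta}u)_{i,\beta}$ has norm at most $C$. By \eqref{eq:small}, the
cells contribute at most
\[
\tfrac1{20}\|u\|_\rho+C\Big(\sum_i\sum_{|\beta|\le k}\sigma_\beta(x_i)^2
\|J_{i,\beta}u\|^2\Big)^{1/2}.
\]

\emph{The remaining region.} This is $x\in M'$, $\yy\le T^{C_2}$, $|\xi|\le R$. Consider there
the operator $u\mapsto\yy^{-\rho}VKu$, defined on the Hilbert completion for $\|\cdot\|_\rho$.
We have $\int_{\yy\le T^{C_2}}\yy^dd\mu=\mathcal O(\log T)$. By Lemma~\ref{lem:HS}, the square
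of the Hilbert--Schmidt norm of this operator is at most
\[
C_*LT^d\big(\eta'+\mathcal O(T^{-d/2}\log T)\big)\le\mathscr N,
\]
if $\eta'$ was chosen small enough. So it has at most $400\mathscr N$ singular values larger than
$\frac1{20}$, and the sum of their $\log^+$ is at most $\mathscr N$. The part of the operator
that corresponds to the other singular values has norm at most $\frac1{20}$.

Adding up, we find that $K$ is bounded on $\mathscr B$ and satisfies the assumption of
Lemma~\ref{lem:vol}. The last region adds at most $C\mathscr N$ to the bound of that lemma. Using
the ranks of the $J_{i,\beta}$, we get
\[
\sum_{|\lambda|\ge1}\log|\lambda|\le(1+2\varepsilon)\mathscr N\sum_{|\beta|\le k}
\int_M\log^+\sigma_\beta\,d\mu+C\mathscr N .
\]
The weight contributes to each integral at most
$\rho\int\log\yy\circ\varphi_t\,d\mu=\rho\int\log\yy\,d\mu\le C$. By \eqref{eq:osel} and dominated
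convergence,
\[
\limsup_{t\to\infty}\ t^{-1}\int_M\log^+\sigma_\beta\,d\mu\le\mu(M)(A-\lambda_\beta)_+ .
\]
Since $C$ is independent of $t$, the proposition follows.
\end{proof}

\subsection{From resonances to eigenvalues}

For $f\in C_c^\infty(M)$ and $\Re s>0$ we have, in $L^2(M)$,
\begin{equation}\label{eq:Q}
(F(s)-K)\Rs(s)f=\mathcal Q(s)f:=\int\mathsf k(\tau)\int_0^\tau
e^{s(\tau-\tau')}e^{\tau'X}f\,d\tau'd\tau .
\end{equation}
If $f$ is supported in $M_0$, then $\mathcal Q(s)f$ vanishes on $\mathscr D\cap\{b<-t-1\}$. So it
belongs to $\mathscr U$, and it is an entire $\mathscr B$-valued function of $s$. By
\eqref{eq:crude}, $S$ extends to a continuous map $\mathscr B\to\mathcal D'(M)$.

\begin{lemma}\label{lem:res}
Let $|\lambda|\ge1$. The number of $s\in\Res$ with $F(s)=\lambda$ is at most the dimension of the
generalized eigenspace $E_\lambda$ of $K$ on $\mathscr B$.
\end{lemma}
\begin{proof}
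Let $f\in C_c^\infty(M_0)$. We claim that on $\{|F|>1/2\}$
\begin{equation}\label{eq:id}
S\Rs(s)f=S(F(s)-K)^{-1}\mathcal Q(s)f,
\end{equation}
where the inverse is taken in $\mathscr B$. Both sides are meromorphic there. The function $F$ is
bounded on $\{\Re s\le0\}$. So, when $|F(s)|$ is large enough, $\Re s>0$ and the Neumann series of
$(F(s)-K)^{-1}\mathcal Q(s)f$ converges both in $L^2$ and in $\mathscr B$. Then \eqref{eq:id}
follows from \eqref{eq:Q}. By the Phragm\'en--Lindel\"of principle, the non-constant entire
function $F$ is unbounded on each component of $\{|F|>1/2\}$. This proves the claim.

Let $\Pi_0$ be the residue of $\Rs$ at a pole $s_0$ with $F(s_0)=\lambda$, and let $Y$ be its
range. By analytic continuation, $\Pi_0$ commutes with $X$ and $e^{\tau X}$, and $X-s_0$ is
nilpotent on $Y$. The space $\Pi_0C_c^\infty(M_0)$ is finite dimensional and invariant under $X$,
hence under all $e^{\tau X}$. Since $M_0$ meets every orbit, each test function is a finite sum of
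flow translates of elements of $C_c^\infty(M_0)$. Therefore $Y=\Pi_0C_c^\infty(M_0)$.

The only eigenvalue of $S$ on $Y$ is $\tilde\psi((s_0-iT)/L)$. It is nonzero because
$F(s_0)\ne0$, so $SY=Y$. The polar part of $(F(s)-K)^{-1}$ at $s_0$ has its range in $E_\lambda$.
Taking residues in \eqref{eq:id} gives $Y\subset SE_\lambda$. The spaces $Y$ attached to distinct
poles are linearly independent, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $t\ge(\log2)/\varepsilon$ large. By \eqref{eq:F}, Lemma~\ref{lem:res} and
Proposition~\ref{prop:eig},
\begin{align*}
\sum_{\substack{s\in\Res\\|\Im s-T|\le L}}(\Re s+A-\varepsilon)_+
&\le\frac1t\sum_{s\in\Res}\log^+|F(s)|\\
&\le\frac{2LT^d}{(2\pi)^{d+1}}\Big((1+2\varepsilon)\mu(M)\sum_\beta(A-\lambda_\beta)_+
+\varepsilon\Big)
\end{align*}
for $L\ge L_0$ and $T$ large. Apply this with $A+\varepsilon$ in place of $A$. As
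$\sum_\beta(A-\lambda_\beta)_+$ is continuous in $A$ and $\varepsilon$ is arbitrary, this is the
theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $A=-\gamma'$. By \eqref{eq:norm}, $K$ has norm at most $1/4$ for $\|\cdot\|_0$ when $t$ is
large. Fix such a $t$ and a large $L$. Consider the rectangle $\gamma'\le\Re s\le1$,
$|\Im s-T|\le1$, on which $|F|\ge1/2$. For $f\in C_c^\infty(M)$, the series
\[
u(s)=\sum_{j\ge0}F(s)^{-j-1}K^j\mathcal Q(s)f
\]
converges for $\|\cdot\|_0$ and is holomorphic near this rectangle. It is bounded uniformly in
$T$, because $\NN_x(u)\le C\|u\|_{C^m}$ and $\mu(M)<\infty$. Near $\Re s=1$ the series also
converges in $L^2$, by \eqref{eq:F}, and its sum is $\Rs(s)f$. Hence $S\Rs(s)f=Su(s)$ on the
rectangle, and \eqref{eq:crude} gives $\langle S\Rs(s)f,f'\rangle=\mathcal O(T^{m/2})$.

As in \eqref{eq:Q}, the difference $\big(\tilde\psi(\frac{s-iT}L)-S\big)\Rs(s)f$ is entire, and it
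is bounded in $L^2$ on the rectangle. There $|\tilde\psi(\frac{s-iT}L)|\ge1/2$. So $\Rs(s)$ has no
pole in the rectangle, and $\langle\Rs(s)f,f'\rangle=\mathcal O(T^{m/2})$. Complex conjugation
treats $\Im s<0$. This proves the first two assertions.

For the last one, choose $\gamma''\in\,]\gamma,\gamma'[$ such that no resonance has real part in
$[\gamma'',\gamma'[$. For a large integer $j$ and $t>0$, the spectral theorem gives
\[
\langle e^{tX}f,f'\rangle=\frac1{2\pi i}\int_{\Re s=1/2}e^{ts}(1-s)^{-j}
\langle\Rs(s)(1-X)^jf,f'\rangle\,ds .
\]
Move the contour to $\Re s=\gamma''$, using the polynomial bound for $\gamma''$. The residues are
the stated ones, because $(1-s)^{-j}\Rs(s)(1-X)^jf-\Rs(s)f$ is holomorphic in $\Re s<1$.
\end{proof}

\section{Explicit computations for congruence surfaces}\label{sec:sharp}

Let $N$ be a hyperbolic surface of finite area. Then $d=1$, $\lambda_\beta=\beta+\frac12$ and
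$\gamma=-\frac12$. We recall why an $L^2$ eigenvalue $\frac14+r_0^2$ of the Laplacian, with
$r_0>0$, gives a resonance $-\frac12+ir_0$ of at least the same multiplicity.

For $f,f'\in C_c^\infty(N)$ lifted to $M$, we have
$\langle e^{tX}f,f'\rangle=2\pi\int\Phi_r(t)\,dE_{f,f'}(r)$. Here $\Phi_r$ is the spherical
function and $E$ is the spectral measure. The finitely many eigenvalues below $\frac14$ contribute
only real poles in $\Re s>-1$. For $r\ge0$, the classical expansion of $\Phi_r$ reads
\[
e^{t/2}\Phi_r(t)=c_1(r)\cos rt+c_2(r)\frac{\sin rt}r+\mathcal O(\langle r\rangle^Ce^{-t}),
\]
where $c_1,c_2$ are real, continuous, polynomially bounded, and have no common zero. The Laplace
transform of the main term is $(c_1z+c_2)/(z^2+r^2)$, with $z=s+\frac12$. By dominated convergence,
\[
\lim_{\epsilon\to0^+}\epsilon\,\big\langle\Rs(-\tfrac12+\epsilon+ir_0)f,f'\big\rangle
=2\pi\,\frac{ir_0c_1(r_0)+c_2(r_0)}{2ir_0}\,E_{f,f'}(\{r_0\}).
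\]
The rank of this bilinear form is the multiplicity of the eigenvalue, which proves the assertion.

For a torsion-free congruence subgroup of $PSL(2,\mathbb Z)$, Selberg proved that the number of
eigenvalues with $0<r_0\le T$ is asymptotic to $\operatorname{vol}(N)T^2/4\pi$; see
\cite[Chapter 11]{Iwa}. This equals $\mu(M)T^2/2(2\pi)^2$. So part (ii) of the Corollary is an
asymptotic equality for $A\le3/2$. Also, infinitely many resonances lie on the line
$\Re s=\gamma$.

\appendix
\section{The linear model}\label{app}

We prove Lemma~\ref{lem:lin}. Rescale $z$ by $h^{1/2}$, so that $T=1$. This multiplies all the
norms on $\R^{2d}$ by the same factor, which we absorb in $f_\beta$ and $E_\beta$.

\medskip\noindent\textbf{Separation of variables.}
Up to a phase, the Fourier transform of $w_\pm f^z$ at $\xi$ is the short-time Fourier transform
of $f$ with window $w_\pm$, at position $z$ and frequency $(q+\xi_p,\xi_q)$. The transforms for two
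nonzero Schwartz windows dominate each other in modulus, after convolution with a rapidly
decreasing function on phase space \cite[Lemma 11.3.3]{Gro}. Our weights are moderate, so any such
window gives equivalent norms.

Consider the unitary operator
\[
\mathcal Uf(\nu,x)=(2\pi)^{-d/2}\int e^{-i\nu\cdot p}f(p,\nu-x)\,dp,
\]
and use the window $\mathcal U^{-1}(\phi_0\otimes\phi_0)$. A change of variables shows that
$\mathcal U$ maps the wave packet attached to $(z,\xi)$ to
\begin{equation}\label{eq:packet}
\phi_{(q+\xi_p,\ \xi_q-p)}\otimes\phi_{(\xi_p,-\xi_q)},
\end{equation}
up to a phase. Let $\mathcal M_{c,j}$ be the space of distributions on $\R^d$ normed by
$\|\langle\xi\rangle^jW_c\mathcal V(\cdot)\|_{L^2}$. Integrating in $z$, we see that $\mathcal U$
identifies $H^{+,j}$ with $L^2(\R^d_\nu;\mathcal M_{1/2,j})$, and $H^-$ with
$L^2(\R^d_\nu;\mathcal M_{2,0})$. It transforms $f(D^{-1}p,Dq)$ into
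$\det D\cdot\mathcal Uf(D\nu,Dx)$.

By \eqref{eq:param}, for $|\beta|\le k$ the monomial $x^\beta$ belongs to $\mathcal M_{1/2,1}$, and
$u\mapsto\partial^\beta u(0)$ is bounded on $\mathcal M_{2,0}$. We define
\[
E_\beta f=\mathcal U^{-1}(f\otimes x^\beta),\qquad
f_\beta(\nu)=(\det D)^{1/2}\,\partial_x^\beta\mathcal Uf(D\nu,0)/\beta! .
\]
For (ii), use \eqref{eq:packet} and the change of window. Restricting both the convolution and the
variable $\xi$ to balls of radius $h^{-1/4}$ costs $o(1)\|f\|$. What remains involves only the
values of $\mathcal Vf$ within distance $\mathcal O(h^{-1/4})$ of $Q_h$, and these points lie in
$Q_h'$.

\medskip\noindent\textbf{The Taylor remainder.}
Write $a=a_1$. For (i), it remains to show that
\begin{equation}\label{eq:rem}
\Big\|u(Dx)-\sum_{|\beta|\le k}\partial^\beta u(0)\frac{(Dx)^\beta}{\beta!}
\Big\|_{\mathcal M_{1/2,0}}\le Ca^{k+1}\|u\|_{\mathcal M_{2,0}} .
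\end{equation}
For $0\le\lambda\le1$, put
\begin{gather*}
\mathcal K_\lambda(\xi',\xi)=\frac{W_{1/2}(\xi')}{W_2(\xi)}
\langle\phi_\xi(\lambda D\,\cdot),\phi_{\xi'}\rangle,\\
\varrho=\langle(\xi_1',\xi_2)\rangle,\qquad
\Delta_\lambda=\langle(\lambda D\xi_1'-\xi_1,\ \lambda D\xi_2-\xi_2')\rangle .
\end{gather*}
By the reproducing formula for coherent states, we must bound on $L^2(\R^{2d})$ the operator with
kernel $\mathcal K_1-\sum_{j\le k}\partial_\lambda^j\mathcal K_0/j!$.

We first check that
\begin{equation}\label{eq:ratio}
\frac{W_{1/2}(\xi_1',\lambda D\xi_2)}{W_2(\lambda D\xi_1',\xi_2)}
\le C\,\frac{\langle\lambda a\varrho\rangle^m}{\varrho^m}.
\end{equation}
Suppose that $|\xi_2|\ge|\xi_1'|$. The denominator is at least $\varrho^m/C$. The numerator is at
most $1$ if $|\lambda D\xi_2|\le|\xi_1'|/2$, and at most $C\langle\lambda a\varrho\rangle^m$
otherwise. Now suppose that $|\xi_2|\le|\xi'_1|$. The numerator is at most $C\varrho^{-m}$. The
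denominator is at least $1/C$ if $|\xi_2|\ge4|\lambda D\xi_1'|$, and at least
$\langle\lambda a\varrho\rangle^{-m}/C$ otherwise. This proves \eqref{eq:ratio}.

The Gaussian integral $\langle\phi_\xi(\lambda D\,\cdot),\phi_{\xi'}\rangle$ decays rapidly in
$\Delta_\lambda$, and each derivative in $\lambda$ costs a factor $a\varrho^2$. Since the weights
are moderate, \eqref{eq:ratio} gives, for every $l$,
\[
|\partial_\lambda^j\mathcal K_\lambda|\le C_l\,a^j\varrho^{2j}(\lambda a+\varrho^{-1})^m
\Delta_\lambda^{-l},\qquad j\le k+1 .
\]
On $\{\varrho\le1/a\}$ we have $\Delta_\lambda\asymp\langle(\xi_1,\xi_2')\rangle$. By Taylor's
formula in $\lambda$, the kernel is there
$\mathcal O(a^{k+1}\varrho^{2k+2-m}\langle(\xi_1,\xi_2')\rangle^{-l})$. Its Hilbert--Schmidt norm is
$\mathcal O(a^{k+1})$, because $m>2k+2+d$.

On $\{\varrho>1/a\}$ we treat the terms separately. The kernel $\partial_\lambda^j\mathcal K_0$ has
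Hilbert--Schmidt norm $\mathcal O(a^{m-j-d})=\mathcal O(a^{k+1})$. The kernel $\mathcal K_1$ is
$\mathcal O(a^m\Delta_1^{-l})$, and the integral of $\Delta_1^{-l}$ in either $\xi$ or $\xi'$ is
$C/\det D$. By Schur's test its norm is at most $Ca^m/\det D\le Ca^{k+1}$. This proves
\eqref{eq:rem}, and Lemma~\ref{lem:lin}.\qed

\end{document}
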